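\documentclass[12pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[hmargin=3.2cm,vmargin=30mm]{geometry}
\usepackage{amsthm,amssymb,amsmath}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}

\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\Aff{\mathrm{Aff}}
\def\Cr{\mathrm{Cr}}
\def\sign{\operatorname{sign}}

\begin{document}

\title{Atoroidal surface bundles with nonzero signature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 57K20, 57R22; Secondary: 30F60, 20F65}

\begin{abstract}
In every sufficiently large fibre genus, we produce a surface bundle over a closed surface which is atoroidal and has nonzero signature. Its monodromy is obtained by moving one half of a fibre of a fixed square-tiled covering.
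\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The signature of a surface bundle over a surface need not vanish. This goes back to Kodaira \cite{Ko}, Atiyah \cite{At} and Hirzebruch \cite{Hi}, whose examples are branched coverings of products of curves. Much more recently, Kent and Leininger \cite{KL} showed that a surface bundle over a surface can be \textit{atoroidal}, in the sense that its fundamental group contains no copy of $\Z^2$. When base and fibre have genus at least two, this means that every nontrivial loop of the base has pseudo-Anosov monodromy.
\par\medskip
Can the two phenomena occur together? The signature of atoroidal bundles was taken up by Lafont, Miller and Ruffoni \cite{LMR}, who proved that it vanishes for many of the Kent--Leininger bundles. These bundles, studied further in \cite{HRW} and \cite{LRS}, all come from one representation of the figure-eight knot group. That group has no rational cohomology in degree two, so by formula \eqref{sign} below the construction never gives a nonzero signature. As far as we know, the question has remained open. We answer it:

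\begin{theorem} \label{main}
For every sufficiently large $g$, there is an oriented bundle with closed fibre of genus $g$, over a closed oriented surface of genus at least two, whose total space is atoroidal and has positive signature.
\end{theorem}

Equivalently, the first Miller--Morita--Mumford class is nonzero on some purely pseudo-Anosov closed surface subgroup of the mapping class group. The proof uses neither \cite{KL} nor hyperbolic $3$-manifolds, so it is also a new construction of atoroidal bundles. We do not prove that the fundamental groups are word-hyperbolic, and we make no claim about complex structures.
\par\medskip
The starting point is an idea of Grivaux and Hubert \cite{GH}. To get loci with fully degenerate Lyapunov spectrum, they fix a branched covering $Y$ of the sphere and mark on $Y$ the fibre of a moving point. The closed surface $Y$ does not feel this motion, although the marked surface describes a Teichm\"uller curve. The monodromy is then pseudo-Anosov except at the cusps, where the fibre collapses onto the ramification points.
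\par\medskip
We use the same device for a covering of the torus with ramification of order two, but we mark only \textit{half} of the fibre. The marked points can then run through the ramification points without colliding. Next, we let the moving point be the developing map of an affine surface of genus two which contains no long straight chain of saddle connections. The closed fibre changes only by affine maps and contributes nothing to the signature, whereas each marked point contributes a positive amount. Finally, we show that for a random choice of the half, no loop has reducible monodromy.
\par\medskip
Several ingredients have precedents. Automorphisms with disjoint graphs are a classical source of Kodaira fibrations (see \cite{GDH}, \cite{CR}). Looking for purely pseudo-Anosov groups among complicated multisections was proposed by Thurston and by Wright, as reported in \cite{KL}. Our treatment of reducing curves is modelled on the criteria of Kra \cite{Kra} and Imayoshi--Ito--Yamamoto \cite{IIY}. The description of an integral affine surface by labelled triangles is borrowed from toric geometry (see for instance \cite{En}).

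\section{Background material}

\subsection{Fibrewise coverings} $ $
\par
All surfaces and bundles are oriented unless stated otherwise. Topological surface bundles with disjoint sections can be smoothed, so we do not distinguish the two categories. If $e$ is the vertical Euler class of a surface bundle $E$ over a closed surface, then $3\sign(E)=e^2$. This number is the value on the base of a cohomology class of degree two of the mapping class group \cite{At}. By the Nielsen--Thurston classification \cite{FM}, a mapping class is pseudo-Anosov if none of its positive powers fixes the isotopy class of an essential non-peripheral simple closed curve.
\par\medskip
We need the following form of the Atiyah--Kodaira construction.

\begin{proposition} \label{cover}
Let $E_0 \rightarrow B$ be a bundle with closed fibre $Y$ over a closed surface of genus at least two, with disjoint sections $D_1, \ldots, D_n$ through points $y_1, \ldots, y_n$ of $Y$. Let $X \rightarrow Y$ be a covering of degree $d$ by a connected surface of genus at least two, branched only over the $y_i$, and let $m(x)$ be its local degree at $x$. After replacing $B$ by a finite cover, it extends to a fibrewise covering $E \rightarrow E_0$, and
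\begin{equation} \label{sign}
\sign(E)=d \,\sign(E_0)-\frac13 \sum_{i=1}^n \, \sum_{x \mapsto y_i} \Bigl(m(x)-\frac{1}{m(x)}\Bigr) D_i^2.
\end{equation}
Suppose moreover that $m(x) \geq 2$ at every point over the $y_i$, and that every nontrivial element of $\pi_1(B)$ has pseudo-Anosov monodromy on $Y \setminus \{y_1, \ldots, y_n\}$. Then $E$ is atoroidal.
\end{proposition}

\begin{proof}
The mapping classes of the marked surface $Y$ which lift to $X$ form a subgroup of finite index. Their lifts form an extension of this subgroup by the finite deck group. The extension virtually splits, since mapping class groups are virtually torsion-free. This gives $E$, and we may assume that each point $x$ over $y_i$ extends to a section $R_x$. We have $R_x^2=D_i^2/m(x)$, and the pull-back $e_0$ of the vertical Euler class of $E_0$ satisfies $e_0 \cdot R_x=D_i^2$. Squaring the Riemann--Hurwitz relation $e=e_0-\sum (m(x)-1) R_x$ gives \eqref{sign}.
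\par\medskip
Under the additional hypotheses, the invariant foliations lift to foliations of $X$ without one-pronged singularities. Hence every nontrivial loop has pseudo-Anosov monodromy on the closed surface $X$. A copy of $\Z^2$ in $\pi_1(E)$ embeds neither in $\pi_1(X)$ nor in $\pi_1(B)$. It would therefore give a nontrivial loop whose monodromy fixes a nontrivial conjugacy class of $\pi_1(X)$, which is impossible.
\end{proof}

\subsection{A singular flat plane} $ $
\par
Give the origin of the torus $\R^2/\Z^2$ the orbifold order two. Let $P$ be the orbifold universal cover, and let
\[
\Pi=\langle a, b \mid [a,b]^2 \rangle
\]
be its deck group. The plane $P$ is a Galois branched covering of $\R^2$. It carries a complete flat metric, with a cone point of angle $4\pi$ at each point over $\Z^2$. The group $\Pi$ is transitive on cone points, with stabilizers conjugate to $\langle [a,b] \rangle$, and acts freely elsewhere.
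\par\medskip
We write $\overline{\Gamma}$ for the image in $\R^2$ of a path $\Gamma$ of $P$, and $\bar g \in \Z^2$ for the translation induced by $g \in \Pi$. The \textit{vector} of a path is the displacement of its image. The vector of a saddle connection is a primitive element of $\Z^2$. The lifts to $P$ of the elements of $\mathrm{SL}(2; \Z)$ form a group $\Aff$, in which $\Pi$ is the kernel of the linear part.
\par\medskip
The space $P$ is $\mathrm{CAT}(0)$. We use the following standard consequences \cite{BH}.
\begin{enumerate}
\item[(P1)] A path is geodesic if and only if it is straight away from the cone points and leaves an angle at least $\pi$ on both sides at each cone point. In particular $\Aff$ sends geodesics to geodesics.
\item[(P2)] Two geodesics have connected intersection. A complete geodesic $L$, or \textit{line}, cuts $P$ into two sides. We say that a geodesic segment \textit{crosses} $L$ if its ends lie strictly on different sides. This holds as soon as some subsegment crosses $L$, and two subsegments with disjoint interiors cannot both cross $L$.
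\item[(P3)] If $g \in \Pi$ has infinite order, the lines it preserves fill a flat strip, possibly of width zero. Orient them in the direction of $g$, and let $L_g$ be the leftmost one. It is a periodic chain of saddle connections, and $\phi L_g=L_{\phi g \phi^{-1}}$ for $\phi \in \Aff$. We call the $L_g$ \textit{periodic lines}.
\end{enumerate}
A linear form $\eta$ on $\R^2$ is \textit{irrational} if it vanishes on no nonzero integer vector. We also regard $\eta$ as a function on $P$. The next lemma is the reason for choosing ramification of order two.

\begin{lemma} \label{saddle}
Let $\Gamma$ and $\Gamma'$ be geodesics made of saddle connections, and let $\eta$ be irrational. Suppose that $\eta$ has a local maximum along $\Gamma$ at an interior point $p$ and a local minimum along $\Gamma'$ at an interior point $q$, or the other way round. Then exactly two elements $g$ of $\Pi$ send $p$ to $q$. For both of them, $g\Gamma$ meets $\Gamma'$ only at $q$, where it passes from one side of $\Gamma'$ to the other.
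\end{lemma}

\begin{proof}
Both $p$ and $q$ are cone points. The level set of $\eta$ cuts a neighbourhood of $q$ into four sectors of angle $\pi$, alternately above and below $\eta(q)$. The two branches of $g\Gamma$ at $q$ enter open lower sectors, and by (P1) they enter different ones. Likewise the two branches of $\Gamma'$ enter the two upper sectors. So the four branches alternate around $q$, and (P2) concludes.
\end{proof}

\section{Moving half of a fibre}

\subsection{An affine surface of genus two} $ $
\par
We begin with the base of the family.

\begin{proposition} \label{base}
There are a triangulated closed surface $\Sigma$ of genus two, a homomorphism $\rho \colon \pi_1(\Sigma) \rightarrow \Aff$, and a $\rho$-equivariant orientation-preserving local homeomorphism $f \colon \widetilde{\Sigma} \rightarrow P$ sending edges to saddle connections, with the following properties.
\begin{enumerate}
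\item[(i)] Along an edge path of $\widetilde{\Sigma}$ without backtracking, two consecutive edges never have opposite vectors, and three consecutive edges are never all parallel.
\item[(ii)] Any two vertices of $\widetilde{\Sigma}$ are joined by an edge path which $f$ maps to a geodesic.
\end{enumerate}
\end{proposition}

\begin{proof}
Glue the sides of a hexagon according to the word $y_1y_1y_2y_2y_3y_3$. The result is a non-orientable surface of Euler characteristic $-1$ with a single vertex. Triangulate it by the three diagonals $x_i$, where $x_i$ goes from the beginning to the end of $y_iy_i$. Around the vertex, the twelve half-edges come in the cyclic order
\[
\text{tail of } x_i, \quad \text{tail of } y_i, \quad \text{head of } y_i, \quad \text{head of } x_i \qquad (i=1,2,3).
\]
Label them $3, 2, 0, -1$ respectively. The two labels of each edge add up to $2$. Let $\Sigma$ be the orientation double cover, with the induced labels.
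\par\medskip
Identify each triangle with a lattice triangle of area $1/2$. Suppose that two triangles $pqr$ and $pqr'$ share the edge $pq$, whose label at $p$ is $k$. We glue them according to the rule
\[
(r-p)+(r'-p)=k\,(q-p).
\]
Read from $q$ with the label $2-k$, the rule is the same. It places $pqr'$ on the other side of $pq$, again as a lattice triangle of area $1/2$. The vectors $v_j$ of the successive edges leaving a vertex satisfy $v_{j-1}+v_{j+1}=k_jv_j$, where $k_0, k_1, \ldots$ is the periodic sequence $3,2,0,-1,\ldots$ In a suitable basis of $\Z^2$, the vectors $v_0, \ldots, v_{11}$ are therefore, row by row,
\[
\begin{array}{cccc}
k=3 & k=2 & k=0 & k=-1 \\ \hline
(1,0) & (1,1) & (1,2) & (-1,-1) \\
(0,-1) & (1,-2) & (2,-3) & (-1,2) \\
(-1,1) & (-2,1) & (-3,1) & (2,-1)
\end{array}
\]
and then $v_{12}=v_0$, $v_{13}=v_1$. This sequence winds exactly twice around the origin. Hence $\Sigma$ is locally modelled on $P$, vertices included, with transition maps in $\Aff$. Let $f$ and $\rho$ be the developing map and the holonomy of this structure.
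\par\medskip
The twelve vectors are distinct, and those labelled $3$ or $0$ are parallel to no other. Every edge has an end labelled $3$ or $0$, so (i) follows.
\par\medskip
Measure the edges of $\widetilde{\Sigma}$ by the length of their images. All lengths are at least one and the graph is locally finite, so two vertices are joined by a shortest edge path. Suppose that this path makes an angle smaller than $\pi$ at some vertex, which we place at the origin. Let $w_0, \ldots, w_l$ be the vectors of the successive edges in this angle, the path using $w_0$ and $w_l$. For $0<j<l$, the label of $w_j$ is positive because the angle is less than $\pi$. No label equals $1$, so it is at least $2$. This says that $w_j$ lies in the triangle with vertices $0, w_{j-1}, w_{j+1}$. Thus the broken line $w_0, \ldots, w_l$ is a convex arc in the triangle with vertices $0, w_0, w_l$, and it is shorter than $|w_0|+|w_l|$. It consists of edges of $\widetilde{\Sigma}$, which contradicts minimality. Now (ii) follows from (P1).
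\end{proof}

We call \textit{admissible} the geodesic segments of $P$ which are images of edge paths of $\widetilde{\Sigma}$. We let $\pi_1(\Sigma)$ act on $P$ through $\rho$.

\begin{corollary} \label{free}
Let $h \neq 1$ in $\pi_1(\Sigma)$, and let $x$ be the image in $P$ of a vertex of $\widetilde{\Sigma}$. The geodesic $[x, h^nx]$ is admissible, and its number of edges tends to infinity with $n$. Moreover, $h$ preserves no line made of parallel saddle connections.
\end{corollary}

\begin{proof}
The first assertion follows from (ii), because $h$ has infinite order and acts properly on $\widetilde{\Sigma}$.
\par\medskip
Suppose that $h$ preserves a line $L$ made of parallel saddle connections. Let $\eta$ be a primitive integral form vanishing on their direction. The components of $\{\eta \in \frac12+\Z\}$ form a locally finite family of lines, disjoint from $L$ and permuted by $h$. If one of them separates $x$ from $h^nx$, it separates one of these two points from $L$. So the number of such lines is bounded independently of $n$. But by (i), among any three consecutive edges of $[x, h^nx]$, one crosses a line of the family. This contradicts (P2).
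\end{proof}

\subsection{Square-tiled surfaces and half-fibres} $ $
\par
Let $N$ be a multiple of $4$, and consider the group of order $2N^2$
\[
G=\langle a, b, z \mid a^N=b^N=z^2=1, \ [a,b]=z, \ z \text{ central} \rangle.
\]
It is the largest two-step nilpotent quotient of $\Pi$ of exponent $N$. So the kernel $\Pi_Y$ of $\Pi \rightarrow G$ is characteristic. It acts freely on $P$, and $Y=P/\Pi_Y$ is a closed square-tiled surface with $\chi(Y)=-N^2$. The group $\Aff$ acts on $Y$ and normalizes $G$. The stabilizer in $G$ of a point of $Y$ is either trivial or $\{1, z\}$.

\begin{definition}
A \emph{half} of $G$ is a subset $S$ containing exactly one element of each coset $\{g, zg\}$.
\end{definition}

If $S$ is a half, the $N^2$ points $sy$, $s \in S$, are distinct for \textit{every} $y \in Y$, cone points included. The following proposition is the main step of the proof. It says that for a good half, the paths traced by these points along any long admissible segment fill $Y$.

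\begin{proposition} \label{fill}
If $N$ is large enough, there is a half $S$ of $G$ with the following property. For every admissible segment $\Gamma$ with $21$ edges and every periodic line $L$, there is an element $g$ of $\Pi$, whose image in $G$ belongs to $S$, such that $g\Gamma$ crosses $L$.
\end{proposition}

\begin{proof}
Let $\Cr(\Gamma, L)$ be the image in $G$ of the set of $g \in \Pi$ such that $g\Gamma$ crosses $L$. We want a half meeting all these sets. For $F \subset G$, let $\|F\|$ be the cardinality of the image of $F$ in $G/\langle z \rangle=(\Z/N\Z)^2$. A uniformly random half misses $F$ with probability at most $2^{-\|F\|}$.
\par\medskip
Replacing $(\Gamma, L)$ by $(\phi\Gamma, g\phi L)$, with $\phi \in \Aff$ and $g \in \Pi$, changes $\Cr(\Gamma, L)$ by an automorphism of $G$ followed by a left translation. There are at most $|G|^3=8N^6$ such \textit{symmetries} of $G$, and they preserve $\|\cdot\|$. It is therefore enough to find a family $\mathcal{F}$ of subsets of $G$ with
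\begin{equation} \label{moment}
\sum_{F \in \mathcal{F}} 2^{-\|F\|}=o(N^{-6}),
\end{equation}
such that each $\Cr(\Gamma, L)$ contains either a whole coset $\{g, zg\}$ or, up to symmetry, a member of $\mathcal{F}$. Implied constants below depend only on $\Sigma$.
\par\medskip
Suppose that some irrational form is monotone neither along $\Gamma$ nor along $L$. It has an interior local extremum on $\Gamma$. By periodicity it has both local maxima and local minima on $L$. Lemma \ref{saddle} then shows that $\Cr(\Gamma, L)$ contains a whole coset. So we may assume that
\begin{equation} \label{mono}
\text{every irrational form is monotone along $\Gamma$ or along $L$.}
\end{equation}
Since $\Gamma$ has two non-parallel edges, some irrational form is not monotone along $\Gamma$. Hence the vectors of the saddle connections of $L$ lie in an open half-plane. There are two cases.
\par\medskip
\noindent \textit{Case 1: all saddle connections of $L$ have the same vector.}
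\par\smallskip
Fix a cone point $q_0$ over the origin, and a saddle connection $\epsilon_0$ leaving it with vector $(1,0)$. Up to symmetry, $L$ is a chain of edges $\epsilon_i=[q_i, q_{i+1}]$, $i \in \Z$, with $q_i$ over $(i,0)$. At $q_i$, the line $L$ bounds exactly one sector of angle $\pi$. Put $\sigma_i=+$ if this sector lies above the horizontal and $\sigma_i=-$ otherwise. Let $a_i \in \Pi$ be the element sending $\epsilon_0$ to $\epsilon_i$. We have $\bar a_i=(i,0)$, and for $i>0$ the element $a_i$ is determined by $\sigma_1, \ldots, \sigma_i$.
\par\medskip
Call \textit{rung} a subsegment of an edge of $\Gamma$, other than the first or the last edge, which joins two consecutive integer heights. To a rung we attach an element $c^+$ of $\Pi$ as follows.
\begin{itemize}
\item If the lower end is a regular point, $c^+$ sends it to the interior of $\epsilon_0$.
\item If the lower end is a cone point, $c^+$ sends it to $q_0$, in such a way that the rung enters the upper sector of angle $\pi$ adjacent to $\epsilon_0$.
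\end{itemize}
Define $c^-$ in the same way, using the upper end and the lower sector. The vectors $\bar c^+$ and $\bar c^-$ lie in adjacent rows of $\Z^2$.
\par\medskip
For every $i$, the segment $a_ic^{\sigma_i}\Gamma$ crosses $L$. This is clear if the relevant end is regular. Otherwise one branch of this segment at $q_i$ enters the open sector of angle $\pi$ bounded by $L$, and by (P1) the other branch is outside the closed sector.
\par\medskip
We claim that there are two rungs and a sign $\tau$ for which the two vectors $\bar c^{\,\tau}$ are distinct modulo $N$. If the rungs do not all lie over the same horizontal strip of $\R^2$, take two of them over adjacent strips. If they do, every rung is a whole edge. Two successive rungs are then adjacent, or separated by one or two horizontal edges. By Proposition \ref{base}(i), either their lower ends or their upper ends differ by a nonzero vector, which is the vector of an edge path of length at most two. The greatest common divisor of the coordinates of such a vector is invariant under $\Aff$, so it takes finitely many values. The claim follows for large $N$.
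\par\medskip
Let $c^{\pm}$ come from the first rung, and let $c'$ be the element of sign $\tau$ of the second. Then $\Cr(\Gamma, L)$ contains the image $F$ in $G$ of
\[
\{a_ic^{\sigma_i} : 1 \leq i \leq N\} \cup \{a_ic' : 1 \leq i \leq N, \ \sigma_i=\tau\}.
\]
Fix $\tau$ and the images of $c^+, c^-, c'$ in $G$, and let $\sigma$ be uniformly distributed in $\{\pm\}^{N}$, with indices read modulo $N$. The first set occupies $N$ distinct cosets of $\langle z \rangle$. Let $A_i$ be the event that $\sigma_i=\tau$ and that $a_ic'$ lies in none of these $N$ cosets. Then $\|F\|$ is $N$ plus the number of events $A_i$ which occur.
\par\medskip
If $\bar c'$ is in neither of the rows of $\bar c^{\pm}$ modulo $N$, then $A_i$ is the event $\sigma_i=\tau$. Otherwise $\bar c' \equiv \bar c^{\,\tau'}+(k,0)$ for a unique sign $\tau'$ and a unique $k \in \Z/N\Z$, with $(\tau', k) \neq (\tau, 0)$. In that case $A_i$ is the event that $\sigma_i=\tau$ and $\sigma_{i+k} \neq \tau'$. In both situations each $A_i$ has probability at least $1/4$, and at least $N/3$ of these events involve pairwise disjoint sets of indices. Therefore
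\[
\sum_{\sigma \in \{\pm\}^N} 2^{-\|F\|} \leq (7/8)^{N/3}.
\]
There are at most $2|G|^3$ choices for $\tau, c^+, c^-, c'$, so these sets $F$ satisfy \eqref{moment}.
\par\medskip
\noindent \textit{Case 2: $L$ has two non-parallel saddle connections.}
\par\smallskip
Let $C$ and $C'$ be the closed convex cones spanned by the vectors of the saddle connections of $\Gamma$ and of $L$. Both have nonempty interior. By \eqref{mono}, neither contains a line, and no line through the origin meets both interiors. After reversing $L$ if necessary, we get
\begin{equation} \label{det}
\det(u, v) \geq 0 \qquad \text{for all } u \in C', \ v \in C.
\end{equation}
Thus $\overline{L}$ meets exactly once each straight line directed by an interior vector of $C$. In particular $\overline{L}+\operatorname{int} C$ and $\overline{L}-\operatorname{int} C$ lie strictly on opposite sides of $\overline{L}$.
\par\medskip
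Up to symmetry, $\Gamma$ belongs to a fixed finite list, since $\Sigma$ is compact, and $L$ passes through $q_0$. By \eqref{det}, $\overline{L}$ is then a Lipschitz graph with a uniform constant. Let $\lambda$ be the arc of $L$ which starts at $q_0$ and stops as soon as its vector $u$ has norm $\sqrt{N}$. Its length is $O(\sqrt{N})$.
\par\medskip
Let $\Gamma'$ be $\Gamma$ with three edges removed at each end, and let $t$ be its vector. Cut $\Gamma'$ into five blocks of three edges. In each block choose two edges with non-parallel vectors $v, w$. Keep the pair for which
\[
m=\det(u,v)+\det(u,w)
\]
is smallest. By \eqref{det}, $\det(u,t) \geq 5m$, and $m \geq c\sqrt{N}$ for some constant $c>0$.
\par\medskip
The straight lines through $\Z^2$ parallel to $v$ or $w$ cut $\R^2$ into open cells of dimensions $0$, $1$ and $2$. Lift this decomposition to $P$, and call \textit{code} of $\lambda$ the sequence of cells it visits. In the coordinates $\det(\cdot\,, v)$ and $\det(\cdot\,, w)$, the decomposition of $\R^2$ is the unit grid. Both coordinates are nondecreasing along $\overline{\lambda}$, with total increase $m$. So $\overline{\lambda}$ changes cell at most $2m+2$ times, with at most three possibilities each time. It visits at most $m+1$ lattice points, and at each of them the lift can continue in two ways. Hence there are $O(18^M)$ codes with $\lceil m \rceil=M$.
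\par\medskip
Let $F$ be the image in $G$ of the set of $g \in \Pi$ such that:
\begin{itemize}
\item $g\Gamma$ avoids the closures of the first and last cells of the code;
\item the ends of $g\Gamma$ are not on $\lambda$;
\item the intersection number of $g\Gamma$ and $\lambda$ is odd.
\end{itemize}
Two arcs with the same code contain the same cone points and are homotopic through arcs with that code. So, for given $\Gamma, v, w$, the set $F$ depends only on the code. For $g$ as above, $g\Gamma \cap L$ is connected, meets $\lambda$ and avoids its ends. It is thus contained in $\lambda$, and $g\Gamma$ crosses $L$. Hence $F \subset \Cr(\Gamma, L)$.
\par\medskip
It remains to bound $\|F\|$ from below. For $n \in \Z^2$, the union of the paths $\overline{\Gamma'}+n+jt$, $j \in \Z$, is a periodic curve at bounded distance from $n+\R t$. It separates the ends of $\overline{\lambda}$ for at least $\det(u,t)-O(1)$ classes $n \in \Z^2/\Z t$. So there are at least $5m-O(1)$ vectors $n$ for which $\overline{\Gamma'}+n$ meets $\overline{\lambda}$. After discarding $O(1)$ of them, $\overline{\Gamma}+n$ avoids $\overline{L} \setminus \overline{\lambda}$ and the closures of the first and last cells. The vector of three consecutive edges of $\Gamma$ is interior to $C$, so the ends of $\overline{\Gamma}+n$ lie strictly on opposite sides of $\overline{L}$. The intersection number of $\overline{\Gamma}+n$ with $\overline{\lambda}$ is therefore odd.
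\par\medskip
Pushing $\lambda$ off the cone points, we see that this number is the sum of the intersection numbers of $\lambda$ with the segments $g\Gamma$ such that $\bar g=n$. One of these is odd, so $F$ contains an element over $n$. Our vectors $n$ have norm $O(\sqrt{N})$, so they are distinct modulo $N$ when $N$ is large. We conclude that $\|F\| \geq 5m-O(1)$. The contribution of all these sets to \eqref{moment} is
\[
O\Bigl(\,\sum_{M \geq c\sqrt{N}} 18^M \, 2^{-5M}\Bigr)=o(N^{-6}). \qedhere
\]
\end{proof}

\subsection{Construction of the bundles} $ $
\par
We can now state and prove the result from which Theorem \ref{main} follows. Fix $N$ and $S$ as in Proposition \ref{fill}. Let $H$ be the finite-index subgroup of $\pi_1(\Sigma)$ whose action on $Y$ commutes with $G$, and put
\[
B=\widetilde{\Sigma}/H, \qquad E_0=(\widetilde{\Sigma} \times Y)/H.
\]
Let $y \colon \widetilde{\Sigma} \rightarrow Y$ be the composition of $f$ with the projection. For $s \in S$, the map $p \mapsto s\,y(p)$ is $H$-equivariant, so it defines a section $D_s$ of $E_0 \rightarrow B$. These sections are disjoint because $S$ is a half.

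\begin{theorem} \label{precise} $ $
\begin{enumerate}
\item The signature of $E_0$ is zero, and $D_s^2=\chi(B)<0$ for all $s \in S$.
\item The monodromy of every nontrivial element of $H$ is pseudo-Anosov on the fibre punctured at the $N^2$ sections.
\end{enumerate}
\end{theorem}

\begin{proof}
The monodromy of the closed fibre factors through $\Aff/\Pi_Y$, which is an extension of $\mathrm{SL}(2;\Z)$ by $G$. This group has no rational cohomology in degree two, so $\sign(E_0)=0$. Since $y$ is an equivariant local homeomorphism, the map $(p,p') \mapsto (p, s\,y(p'))$ identifies a neighbourhood of the diagonal of $B \times B$ with a neighbourhood of $D_s$. It preserves orientations, and (1) follows.
\par\medskip
Suppose that (2) fails. Passing to a power, we get $h \neq 1$ in $H$ whose monodromy fixes an oriented essential non-peripheral curve. Let $(x_t)_{t \in \R}$ be a path in $P$ with $x_{t+1}=hx_t$, and let $y_t$ be its image in $Y$. Any two such paths are equivariantly homotopic, and the configuration $Sy_t$ never degenerates. So any of them can be used to compute the monodromy. For each choice, there is thus an isotopy of oriented simple closed curves
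\[
c_t \subset Y \setminus Sy_t, \qquad c_{t+1}=hc_t.
\]
Either $c_t$ is essential in $Y$, or it bounds a disc containing at least two marked points.
\par\medskip
\noindent \textit{The curve is essential in $Y$.} Take for $x_0$ the image of a vertex of $\widetilde{\Sigma}$, and fix $s \in S$. Each lift of $s^{-1}c_0$ to $P$ is at bounded distance from the periodic line of the positive generator of its stabilizer in $\Pi_Y$. These oriented lines form a locally finite family $\mathcal{L}_s$, which is a single $\Pi_Y$-orbit. By (P3), it is preserved by $h$. For $L \in \mathcal{L}_s$, let $L(t)$ be the corresponding lift of $s^{-1}c_t$. We have $(hL)(t+1)=h(L(t))$.
\par\medskip
The point $x_t$ is never on $L(t)$, so it lies on the same side of $L(t)$ for all $t$. Outside a finite subset $\mathcal{E}$ of $\mathcal{L}_s$, the point $x_0$ lies strictly on the same side of $L$ as of $L(0)$. Consequently, outside $h^n\mathcal{E}$, the point $x_n$ lies strictly on the same side of $L$ as of $L(n)$. It follows that $[x_0, h^nx_0]$ crosses at most $2|\mathcal{E}|$ lines of $\mathcal{L}_s$, for every $n$.
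\par\medskip
Now apply Proposition \ref{fill} to the periodic line of a lift of $c_0$. It shows that every subsegment of $[x_0, h^nx_0]$ with $21$ edges crosses a line of one of the families $\mathcal{L}_s$. By Corollary \ref{free} and (P2), the number of lines crossed tends to infinity with $n$. This is a contradiction.
\par\medskip
\noindent \textit{The curve bounds a disc.} Let $sy_t$ be a marked point in the disc. Apply $s^{-1}$, which commutes with $h$ on $Y$, and replace $S$ by the half $S'=s^{-1}S$. The disc now contains $y_t$. Let $\Delta_t \subset P$ be its lift containing $x_t$, so that $\Delta_{t+1}=h\Delta_t$. This lift contains a second marked point $gx_t$, where $g \in \Pi$ has image in $S' \setminus \{1\}$. In particular $\bar g \neq 0$.
\par\medskip
The points $ghx_0$ and $hgx_0$ belong to $\Delta_1$ and have the same image in $Y$, so they are equal. The element $(hg)^{-1}gh$ lies in $\Pi_Y$, which acts freely. Hence $h$ commutes with $g$. It therefore preserves the oriented line $L=L_g$, and its linear part fixes $\bar g$, so is unipotent. By Corollary \ref{free}, $L$ has two non-parallel saddle connections. The linear part of $h$ permutes the finitely many vectors of saddle connections of $L$, so it has finite order and must be trivial. Thus $h$ is an isometry translating along $L$.
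\par\medskip
Deform the path $(x_t)$, together with the discs, so that it parametrizes $L$. The discs $\Delta_t$ have bounded diameter. Choose an irrational form which is not monotone along $L$, and shift time so that it has a local maximum at $x_0$. It has another one at $gx_0$, hence a local minimum at some point $q$ strictly between $x_0$ and $gx_0$. One of the two elements of $\Pi$ sending $x_0$ to $q$ has its image in $S'$. Call it $k$. By Lemma \ref{saddle}, the marked point $kx_t$ meets $L$ only at time $0$, when it passes through $q$ from one side to the other. Its distance to $L$ is a convex function of $t$, so it tends to infinity with $|t|$. Hence $kx_t$ is outside $\Delta_t$ for large $|t|$, and therefore for all $t$.
\par\medskip
Close up the segment $[x_t, gx_t]$ of $L$ by a path in $\Delta_t$. For $t \neq 0$, the winding number of this loop around $kx_t$ is well defined and locally constant in $t$. It vanishes for large $|t|$, so it vanishes for all $t \neq 0$. But it jumps by $\pm 1$ at $t=0$, when $kx_t$ passes through the interior of the segment. This contradiction ends the proof.
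\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $X \rightarrow Y$ be a connected covering of degree $d$, branched only over the $N^2$ marked points, with local degree at least two at all their preimages. By Proposition \ref{cover} and Theorem \ref{precise}, after replacing $B$ by a finite cover we obtain an atoroidal bundle $E \rightarrow B$ with fibre $X$ and
\[
\sign(E)=-\frac{\chi(B)}{3} \sum_x \Bigl(m(x)-\frac{1}{m(x)}\Bigr)>0.
\]
If the marked points have $k$ preimages in total, the genus $g$ of $X$ satisfies $2g-2=2dN^2-k$. Over a closed oriented surface of positive genus, all branch data with even total ramification are realized by a connected covering \cite{EKS}. For $d \geq 6$, we may give each marked point one, two or three preimages, all ramified. So $k$ can be any even number between $N^2$ and $3N^2$. Letting $d$ vary, we reach every $g$ with $2g-2 \geq 9N^2$.
\end{proof}

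The simplest example is a double covering branched at all the marked points. Its genus is $1+3N^2/2$, and the resulting atoroidal bundle satisfies
\[
\sign(E)=-\frac{N^2}{2}\,\chi(B)=\frac{\chi(E)}{6}.
\]

\end{document}
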